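# Relaxation to the Mass Shell in the Massless Nelson Model at All Energies and Couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a quantum particle coupled linearly to a massless scalar field, with no infrared regularization. The interaction has a smooth ultraviolet cut-off, and the limiting speed of the particle is below that of the bosons. We prove that every state relaxes to the mass shell: once the outgoing radiation is subtracted, the remaining energy and momentum satisfy the ground state dispersion relation. This holds for every non-zero coupling constant and on the whole Hilbert space. We also show that no excited mass shell exists, in Fock space or in a coherent representation. The asymptotic velocity is the gradient of the dispersion relation wherever that gradient exists. The proof continues the vanishing decay amplitudes of a stationary state analytically to very hard bosons, where they can be computed.

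**Keywords:** Nelson Model, Infraparticle, Mass Shell, Compton Scattering, Crossing.

## 1 Introduction and Definition of the Model

A charge coupled to a massless Bose field is surrounded by infinitely many soft bosons. The lower boundary of its energy–momentum spectrum, the mass shell, is therefore carried by states outside Fock space [Fr73, DH]. For the Nelson model these states were constructed by Fröhlich [Fr73] and Pizzo [Pi03]. Bachmann, Deckert and Pizzo [BDP] obtained them at small coupling with both cut-offs removed. Hasler, Hinrichs and Siebert [HHS] reached arbitrary coupling with an ultraviolet cut-off. Scattering states built on the mass shell appear in [Pi05, CFP, BDG].

These constructions describe Compton scattering in full only if the mass shell is the one possible fate of the particle. The particle might instead bind part of the field in an excited configuration that never radiates. At strong coupling the Golden Rule says nothing about such states.

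The results known to us avoid either the infrared problem or the non-perturbative regime. Fröhlich, Griesemer and Schlein [FGS04] proved asymptotic completeness of Compton scattering with an infrared cut-off, at small coupling and bounded energy. Dybalski and Møller [DM] treated massive bosons below the two-boson threshold. Local decay near the mass shell is known at small coupling [CFFS]. For confined systems see [DGK, FS]. Relaxation of general states is known for a classical particle, by work of Komech and Spohn [KS].

**We obtain three results**, for all couplings and all energies.

1. No Weyl operator can lower the energy of an approximately stationary state.
2. The mass shell is unique: there are no excited eigenstates, proper or dressed.
3. Every state consists of outgoing radiation and a particle on the mass shell.

**Scope.** We use a kinetic energy whose speed is bounded by some $c<1$, the bosons having speed $1$. This excludes Cherenkov radiation (see [DFP]) and is essential to the proof. The kinetic energies $p^2/2$ and $\sqrt{p^2+m^2}$ are not covered, and the ultraviolet cut-off is not removed. We also do not identify the representation of the softest outgoing bosons. Theorem 2.1(ii) reduces that remaining part of asymptotic completeness to an arbitrarily small neighborhood of the mass shell.

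**Definition of the model.** Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with energy $H^f=d\Gamma(|k|)$ and momentum $P^f=d\Gamma(k)$. On $\mathcal H=L^2(\mathbb R^3)\otimes\mathcal F$ consider

$$H=\Theta(p)+H^f+\int dk\,v(k)\big(a(k)e^{ikx}+a^*(k)e^{-ikx}\big),$$

$$\Theta(p)=c\sqrt{p^2+m^2},\qquad v(k)=g\,\frac{\varrho(k)}{(2\pi)^{3/2}\sqrt{2|k|}} .$$

Throughout, $0<c<1$, $m>0$, $g\in\mathbb R\setminus\{0\}$, and $\varrho$ is a real radial Schwartz function without zeros, such as a Gaussian. Since $\varrho(0)\ne0$, the coupling has the physical infrared singularity. For $m=c$ one has $\Theta(p)=c^2+p^2/2+O(p^4)$.

The total momentum $P=p+P^f$ is conserved. Put $b(k)=e^{ikx}a(k)$, $\Phi(f)=b(f)+b^*(f)$ and $W(f)=e^{i\Phi(f)}$. The fiber Hamiltonians on $\mathcal F$ are

$$H_P=\Theta(P-P^f)+H^f+\Phi(v).$$

Because $|P^f|\le H^f$ and $c<1$, they are self-adjoint on $D(H^f)$. They satisfy $H_P\ge\frac12H^f-C$ and $\|H_P-H_{P'}\|\le c|P-P'|$.

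The mass shell is $E_P=\inf\operatorname{Spec}H_P$. It is radial and $c$-Lipschitz, and $E_P-CP^2$ is concave. Hence the set $\mathcal R$ on which $E$ is differentiable omits at most countably many spheres, and $\nabla E$ is continuous on $\mathcal R$.

**The radiation field.** Let $\mathfrak h_*$ be the space with norm $\|f\|_*=\|(1+|k|^{-1/2})f\|$. The following facts are of a standard type [Fr73, FMS, FGS01, DG]. A proof is given in Appendix B.

**Proposition 1.1.**

(i) *For $f\in\mathfrak h_*$ and $f_t=e^{-it|k|}f$, the limits*
$$W^+(f)=\operatorname*{s-lim}_{t\to\infty}e^{itH}e^{i(a(f_t)+a^*(f_t))}e^{-itH}$$
*exist and form a regular Weyl system.*

(ii) *Its annihilation operators $a^+(k)$ define self-adjoint operators*
$$(H^{\rm rad},P^{\rm rad})=\int dk\,(|k|,k)\,a^{+*}(k)a^+(k).$$
*These commute with each other and with $H$ and $P$, and $|P^{\rm rad}|\le H^{\rm rad}$. The operators*
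$$H^{\rm el}=H-H^{\rm rad},\qquad P^{\rm el}=P-P^{\rm rad}$$
*commute with all $W^+(f)$.*

(iii) *Let $T\neq0$ be a projection commuting with all $W^+(f)$. Then $T\,\mathbb 1(H^{\rm rad}\le\delta)\ne0$ for every $\delta>0$.*

## 2 Main Results

**Relaxation.** The operators $H^{\rm el}$ and $P^{\rm el}$ are the energy and momentum that are never radiated.

**Theorem 2.1.**

(i) *On all of $\mathcal H$,*
$$H^{\rm el}=E_{P^{\rm el}} .$$
*In particular $(1-c)H^{\rm rad}\le H-E_P\le(1+c)H^{\rm rad}$.*

(ii) *For every $\delta>0$, the vectors $W^+(f)\psi$ with $f\in\mathfrak h_*$ and $\psi\in\operatorname{Ran}\mathbb 1(H\le E_P+\delta)$ span a dense subspace of $\mathcal H$.*

(iii) *If $\psi\in\operatorname{Ran}\mathbb 1(P^{\rm el}\in\mathcal R)$ and $F$ is bounded and continuous, then*
$$\lim_{t\to\infty}e^{itH}F(x/t)e^{-itH}\psi=F(\nabla E_{P^{\rm el}})\,\psi .$$

The analogous statements hold for $t\to-\infty$. We do not decide whether the exceptional spheres actually occur.

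**Uniqueness of the mass shell.** In [Pi03, BDP, HHS] the mass shell is obtained from approximate eigenvectors that converge after a Bogolyubov transformation. The next theorem shows that no other eigenvalue can arise in this way.

**Theorem 2.2.** *Let $\alpha_\nu\in L^2(\mathbb R^3)$ be such that $|k|^{1/2}\alpha_\nu$ converges in $L^2$. Let $\phi_\nu\to\phi\ne0$ in the norm of $D((H^f)^{1/2})$. If $W(\alpha_\nu)\phi_\nu\in D(H^f)$ and $(H_P-\lambda)W(\alpha_\nu)\phi_\nu\to0$, then $\lambda=E_P$.*

**Stationary states.** A *Weyl sequence at* $(\lambda,P)$ is a sequence of unit vectors $\psi_\nu\in D(H^f)$ with $(H_P-\lambda)\psi_\nu\to0$. Such sequences exist above the mass shell, since bosons far from the particle can carry energy. Both theorems rest on the following one.

**Theorem 2.3.** *For every Weyl sequence at $(\lambda,P)$, every $f\in\mathfrak h_*$ and every $\eta>0$,*
$$\lim_{\nu\to\infty}\big\|\mathbb 1(H_P\le\lambda-\eta)\,W(f)\psi_\nu\big\|=0 .$$

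The proof has three steps.

1. A stationary state cannot radiate, so its amplitudes for decay into several bosons vanish (Section 4).
2. The particle is slower than the bosons, so these amplitudes are analytic in the boson frequencies. They therefore also vanish when some bosons are absorbed and have arbitrarily high energy (Section 5).
3. At suitably tuned high energies the particle moves along straight segments with speed $c$. The amplitudes then reduce to products of resolvents of van Hove Hamiltonians, and these generate all Weyl operators.

Sections 6 and 7 turn Theorem 2.3 into Theorems 2.2 and 2.1.

Several ingredients have known origins. Deriving analyticity in the frequency from causality goes back to Gell-Mann, Goldberger and Thirring [GGT]. The idea that absence of production forces absence of scattering is due to Aks [Ak]. The pull-through formula and the lattice approximation are used as in [Fr73]. The radial position variable of Section 7 comes from [JP, Ge].

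**Notation.**

1. $C$ denotes a constant that may change from line to line.
2. $\|\xi\|_j=\|(1+H^f)^j\xi\|$, and $\mathcal F^\infty$ is the space on which all these norms are finite.
3. Four-vectors are written $\kappa=(\kappa^0,\vec\kappa)$. We put $V_+=\{\kappa\in\mathbb R^4:\kappa^0>|\vec\kappa|\}$ and $C_+=\{(|k|,k):k\ne0\}$.
4. $\ell=(1,n)$, $\ell'=(1,n')$ and $\ell_i=(1,n_i)$, where $n,n',n_i$ are unit vectors.

## 3 Tools

We use the standard bound

$$\|\Phi(f)\xi\|\le C\|f\|_*\|\xi\|_{1/2}. \tag{3.1}$$

Fix $(\lambda,P)$. For complex $\kappa$ with $|\operatorname{Im}\vec\kappa|<m/2$ define

$$D(\kappa)=H_{P-\vec\kappa}+\kappa^0-\lambda,\qquad \gamma(\kappa)=|\operatorname{Im}\kappa^0|-c\,|\operatorname{Im}\vec\kappa| .$$

Let $\mathcal T$ be the set of such $\kappa$ with $\gamma(\kappa)>0$. The two lemmas below are proved in Appendix A.

**Lemma 3.1.**

(i) *$D(\kappa)-D(0)$ is bounded, commutes with $H^f$, and is norm-analytic in $\kappa$. On $\mathcal T$ the inverse $R(\kappa)=D(\kappa)^{-1}$ exists, and $\|R(\kappa)\|\le1/\gamma(\kappa)$.*

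(ii) *If $w\in D(H^f)$ and $\|D(\kappa)w\|_j<\infty$, then $\|w\|_{j+1}\le C(\|D(\kappa)w\|_j+\|w\|)$, locally uniformly in $\kappa$.*

(iii) *On $\mathcal T$ one has $\|R(\kappa)\xi\|_j\le C\|\xi\|_j$, where $C$ depends on $\kappa$ only through a lower bound on $\gamma(\kappa)$.*

For $\tau\in\mathbb R^4$ and a unit vector $e$ put

$$d(\tau)=\tau^0+c|\vec\tau|,\qquad X(e)=H^f+c\,e\cdot P^f+\Phi(v).$$

The van Hove Hamiltonian $X(e)$ is self-adjoint on $D(H^f)$ and bounded below. Note that $d(\tau)\ne0$ for every non-zero null vector $\tau$. We call $\tau\neq 0$ *resonant* if $d(\tau)=0$.

**Lemma 3.2.** *Let $\kappa$ range over a compact subset of $\mathcal T$, and let $L\to\infty$.*

(i) *If $d(\tau)\ne0$, then $L\,R(L\tau+\kappa)\xi\to\xi/d(\tau)$.*

(ii) *If $\tau$ is resonant, then $R(L\tau+\kappa)\xi\to(X(e)+\zeta)^{-1}\xi$, where*
$$e=\vec\tau/|\vec\tau|,\qquad \zeta=\kappa^0+c\,e\cdot(\vec\kappa-P)-\lambda .$$

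*In both cases the $\|\cdot\|_j$-norm of the error is at most $C_jL^{-1}\|\xi\|_{j+2}$.*

## 4 Decay Amplitudes of a Stationary State

Fix a Weyl sequence at $(\lambda,P)$. Applying $\mathbb 1(|H_P-\lambda|\le1)$ changes it by a null sequence. By Lemma 3.1(ii) we may therefore assume it is *regular*, meaning bounded in every norm $\|\cdot\|_j$.

**The limit space.** Fix a free ultrafilter on $\mathbb N$. Bounded sequences in $\mathcal F$, modulo null sequences, form a Hilbert space with scalar product $\lim\langle\xi_\nu,\eta_\nu\rangle$ along the ultrafilter. Let $\mathcal K$ be the closure of the regular sequences in this space.

By interpolation, a regular null sequence is null in every $\|\cdot\|_j$. Operators that are continuous on $\mathcal F^\infty$ therefore act termwise on the classes of regular sequences, and we keep their names. Since the resolvents act termwise, $H^f$, $P^f$, $H_{P'}$ and $X(e)$ are essentially self-adjoint on these classes. Their unitary groups also act termwise.

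Let $\mathcal K^\infty=\bigcap_jD((H^f)^j)\subset\mathcal K$. The regular classes are dense in $\mathcal K^\infty$ for each norm, so Section 3 remains valid in $\mathcal K$. By (3.1), the operators $W(f)$, $f\in\mathfrak h_*$, leave $\mathcal K$ invariant and are strongly continuous in $f$.

The Weyl sequence defines a unit vector $\psi\in\mathcal K^\infty$ with $D(0)\psi=0$. From now on, an *analytic* vector function is one that is analytic in every norm $\|\cdot\|_j$.

**Amplitudes.** Given four-momenta $\kappa_i$ and a finite set $S$ of indices, write $\kappa_S=\sum_{i\in S}\kappa_i$. We study the recursion

$$u_\emptyset=\psi,\qquad D(\kappa_S)\,u_S=\chi_S:=\sum_{i\in S}u_{S\setminus\{i\}} . \tag{4.1}$$

If $\kappa_S\in\mathcal T$, it is solved by $u_S=R(\kappa_S)\chi_S$. For real $\kappa_S$, solvability is a non-trivial condition. Physically, it means that the transition amplitude $\langle\varphi,\chi_S\rangle$ vanishes for all generalized eigenvectors $\varphi$ with $D(\kappa_S)\varphi=0$.

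**Lemma 4.1.** *Let $U\subset\mathbb R^N$ be open, and let $\kappa:U\to\mathbb R^4$ and $\chi:U\to\mathcal K^\infty$ be real-analytic. Suppose that at each point some directional derivative $\tau$ of $\kappa$ satisfies $\tau^0>c|\vec\tau|$. If $w\in L^2_{\rm loc}(U;\mathcal K)$ solves*
$$D(\kappa(\xi))w(\xi)=\chi(\xi)\quad\text{for a.e. }\xi,$$
*then $w$ agrees a.e. with an analytic solution.*

*Proof.* We work near one point, and let $e$ be the corresponding direction. Write $D(\xi)=D(\kappa(\xi))$. Since $|\nabla\Theta|\le c$, we have $\partial_eD\ge c'>0$ near the point.

First, the solution is unique in $L^2_{\rm loc}$. Indeed, if $Dw_0=0$ and $\varphi\ge0$ is a test function, then

$$0=\int\varphi(\xi)\Big\langle w_0(\xi+he),\frac{D(\xi+he)-D(\xi)}h\,w_0(\xi)\Big\rangle d\xi\ \xrightarrow[h\to0]{}\ \int\varphi\,\langle w_0,\partial_eD\,w_0\rangle .$$

Hence $w_0=0$.

Now let $y$ be small and lie in a narrow open convex cone around $e$. Then $\gamma(\kappa(\xi\pm iy))\ge c''|y|$. So $w_\pm=D^{-1}\chi$ is holomorphic on the two wedges $\{\xi\pm iy\}$. With $\xi'=\xi\pm iy$,

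$$w_\pm(\xi')-w(\xi)=D(\xi')^{-1}\big\{\chi(\xi')-\chi(\xi)-(D(\xi')-D(\xi))w(\xi)\big\}.$$

The right side is bounded in $L^2_{\rm loc}$ as $y\to0$. Every weak limit point of $w_\pm(\cdot\pm iy)$ solves the equation, and so equals $w$.

Thus $w_+$ and $w_-$ have the same distributional boundary value. The edge-of-the-wedge theorem [SW, Theorem 2-16] says that two such functions extend to one holomorphic function, on a complex neighborhood depending only on the wedges. Apply it to scalar products with fixed vectors. The extension solves the equation by analytic continuation, and it is analytic in every norm by Lemma 3.1(ii). ∎

**Lemma 4.2.** *The recursion (4.1) has real-analytic solutions for all $\kappa_1,\dots,\kappa_M\in C_+$. If $D(\kappa)u(\kappa)=\psi$ has a real-analytic solution on $V_+$, the same holds with one additional momentum $\kappa_0\in V_+$.*

*Proof.* Let $\kappa_i=(|k_i|,k_i)$ and $B_S=\prod_{i\in S}\big(-b(k_i)/v(k_i)\big)$. In $\mathcal F$ we have

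$$\int\prod_{i\in S}|k_i|\,v(k_i)^2\,dk_i\ \|B_S\xi\|^2\le\|\xi\|^2_{|S|/2}, \tag{4.2}$$

and the pull-through formula reads

$$D(\kappa+\kappa_S)B_S\xi=B_SD(\kappa)\xi+\sum_{i\in S}B_{S\setminus\{i\}}\xi . \tag{4.3}$$

For a regular sequence $\xi=(\xi_\nu)$, define the $\mathcal K$-valued function $B_S\xi$ by

$$\langle F\otimes\eta,B_S\xi\rangle=\lim\langle F\otimes\eta_\nu,B_S\xi_\nu\rangle .$$

Here $\eta\in\mathcal K$, and $F\in L^2$ is compactly supported in $\{k_i\ne0\}$. The bound (4.2) persists, so $B_S$ extends to $\mathcal K^\infty$.

This limit commutes with multiplication by norm-continuous operator functions of the $k_i$, since those are locally uniform limits of step functions. Rewrite (4.3) using $(D(\kappa+\kappa_S)+i)^{-1}$, which is such a function. Then (4.3) passes to the limit and holds in $\mathcal K$.

Consequently $u_S=B_S\psi$ and $u_{S\cup\{0\}}=B_Su(\kappa_0)$ are locally square integrable solutions of (4.1). They are analytic by Lemma 4.1 and induction on $|S|$. The required direction is the radial one in any $k_i$. ∎

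We next show that solvability survives limits and analytic continuation. Consider a line $s\mapsto\kappa+s\tau$ with $\kappa,\tau$ real, $\tau^0=1$ and $|\vec\tau|\le1$. A function $\chi(s)$, analytic near a real point $s_0$, is called *divisible at* $s_0$ if

$$D(\kappa+s\tau)w(s)=\chi(s)$$

has an analytic solution near $s_0$. For non-real $s$ that solution is necessarily $R(\kappa+s\tau)\chi(s)$.

**Lemma 4.3.**

(i) *Let $\chi$ be bounded and analytic on a disc $|s-s_0|<r\le m/4$, and divisible at each real point of it. Then*
$$\|w(s)\|\le\frac{2r}{(1-c)(r^2-|s-s_0|^2)}\,\sup\|\chi\| .$$
*Such functions are closed under uniform limits, and $w$ depends continuously on $\chi$.*

(ii) *Let $Z\subset\mathbb C^N$ be open and connected, and let $\chi(s,z)$ be analytic near $\{s_0\}\times Z$. Suppose an analytic solution $w(s,z)$ exists near one point of $\{s_0\}\times Z$. Then one exists near every point.*

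*Proof.* (i) The local solutions combine to one on the disc. On the circle $|s-s_0|=r'<r$ we have

$$\|w(s)\|\le\frac{\sup\|\chi\|}{(1-c)|\operatorname{Im}s|},\qquad |(s-s_0)^2-r'^2|=2r'|\operatorname{Im}s| .$$

Apply the maximum principle to $((s-s_0)^2-r'^2)w(s)$ and let $r'\to r$. The other claims follow from this bound and Lemma 3.1(ii).

(ii) Restrict $z$ to a relatively compact connected open set containing the given point, and take the disc small. Then $z\mapsto\chi(\cdot,z)$ is analytic with values in the Banach space of bounded analytic functions on the disc. On an open set it takes values in the closed subspace of (i), so it does so everywhere. The solution is the image of $\chi(\cdot,z)$ under a continuous linear map. ∎

## 5 Continuation to Hard Bosons

We first remove the restriction that the emitted four-momentum be null.

**Proposition 5.1.** *The equation $D(Q)u(Q)=\psi$ has a real-analytic solution on $V_+$.*

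*Proof.* Fix $n'\ne\pm n$ and $\Delta'>0$. We use two collinear pairs,

$$\kappa_1=z\ell,\qquad\kappa_2=(\Delta-z)\ell,\qquad\kappa_3=z'\ell',\qquad\kappa_4=(\Delta'-z')\ell' .$$

Their total $\Delta\ell+\Delta'\ell'$ does not depend on $z$ or $z'$. For $0<z<\Delta$ and $0<z'<\Delta'$, Lemma 4.2 gives analytic solutions of (4.1). We write $u(\Delta\ell)$ for the one-boson solution, which is analytic at every $\Delta>0$.

*Step 1: continuation.* For $0<\operatorname{Im}z<m/8$ and $\Delta$ near a positive number, the vectors $u_1$ and $u_2$ are given by resolvents. Apply Lemma 4.3(ii) along $\Delta\mapsto\Delta\ell$, starting near $z=\Delta/2$. It shows that $u_{12}$ continues analytically to all these $z$. The same holds for $u_{34}$.

Now let $(z,z')$ range over the convex set

$$Z=\Big\{0<\operatorname{Im}z'<\tfrac{1-c}{2(1+c)}\operatorname{Im}z,\quad \operatorname{Im}z<m/8\Big\}.$$

Put $y=\operatorname{Im}z$ and $y'=\operatorname{Im}z'$, and take $\Delta$ real. For each non-empty proper subset $S$ other than $\{1,2\}$ and $\{3,4\}$, the vector $\operatorname{Im}\kappa_S$ is one of

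$$\pm y\ell,\qquad \pm y'\ell',\qquad \pm y\ell\pm y'\ell' .$$

Hence $\kappa_S\in\mathcal T$. This remains true for $\Delta$ in a disc whose radius is a small multiple of $y'$.

So $\chi_{1234}$ is analytic on $Z$. Near $(z,z')=(\Delta/2,\Delta'/2)$ it agrees with the function given by Lemma 4.2. By Lemma 4.3(ii), for all $(z,z')\in Z$ it is divisible along $\Delta\mapsto\Delta\ell+\Delta'\ell'$ at every $\Delta>0$.

*Step 2: the hard limit.* The function

$$a\mapsto d(\ell'-a\ell)=1-a+c|n'-an|$$

is positive at $a=1$ and negative for large $a$. Let $a>1$ be a zero. Since $n'\ne-n$, we have $a-1<c(1+a)$, that is,

$$a(1-c)<1+c. \tag{5.1}$$

Take $z=-aL+\sigma+iy$ and $z'=L+iy'$, with $\sigma$ real, and let $L\to\infty$. The leading parts of $\kappa_1,\dots,\kappa_4$ are $L$ times $-a\ell$, $a\ell$, $\ell'$, $-\ell'$. The reciprocals of their $d$-values are

$$r_1=-\frac1{a(1-c)},\qquad r_2=\frac1{a(1+c)},\qquad r_3=\frac1{1+c},\qquad r_4=-\frac1{1-c}.$$

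The pair $\{1,3\}$ is resonant. The pairs $\{2,4\}$, $\{2,3\}$ and $\{1,4\}$ are not, because

$$d(a\ell-\ell')=2(a-1)>0,\qquad d(a\ell+\ell')>0,\qquad d(-a\ell-\ell')<0 .$$

Lemma 3.2 gives $Lu_i\to r_i\psi$, and shows that $u_{24}$, $u_{23}$ and $u_{14}$ are $O(L^{-2})$. Together with Lemma 4.3(i) it also gives

$$Lu_{12}\to(r_1+r_2)\,u(\Delta\ell),\qquad Lu_{34}\to(r_3+r_4)\,u(\Delta'\ell'),$$

$$Lu_{13}\to(r_1+r_3)(X(e)+\zeta)^{-1}\psi .$$

Here $e$ is the direction of $n'-an$, and $\zeta=(1+c\,e\cdot n)\sigma+\text{const}$ does not depend on $\Delta$.

The triples $123$, $124$, $134$ and $234$ have the same leading parts as the single indices $3$, $4$, $1$ and $2$. Therefore

$$L^2\chi_{1234}\to(r_1+r_2)(r_3+r_4)\big[u(\Delta\ell)+u(\Delta'\ell')\big]+(r_1+r_3)^2(X(e)+\zeta)^{-1}\psi .$$

The convergence is uniform on a small disc around any positive $\Delta$. By Lemma 4.3(i) the limit is divisible.

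The bracket is divisible by Lemma 4.2, applied to the two bosons $\Delta\ell$ and $\Delta'\ell'$. Moreover $r_1+r_3\ne0$ by (5.1). Hence $\zeta(X(e)+\zeta)^{-1}\psi$ is divisible. Letting $\sigma\to\infty$, we conclude that the constant function $\psi$ is divisible at every $\Delta>0$.

*Step 3: conclusion.* Fix $n$. Every $Q\in V_+$ with $\vec Q$ not parallel to $n$ has the form $\Delta\ell+\Delta'\ell'$ considered above. So for a.e. $Q\in V_+$ the limit

$$u(Q)=\lim_{\eta\downarrow0}R(Q+i\eta\ell)\psi$$

exists and solves the equation. It is locally bounded by Lemma 4.3(i), and hence analytic by Lemma 4.1. ∎

One momentum may now be taken off the light cone, so the others can be varied independently. Let $\mathcal K_\ge$ be the range of $\mathbb 1(H_P\ge\lambda)$ in $\mathcal K$.

**Proposition 5.2.** *For all $M$, all unit vectors $e_1,\dots,e_M$ and all non-real $\zeta_1,\dots,\zeta_M$,*
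$$(X(e_M)+\zeta_M)^{-1}\cdots(X(e_1)+\zeta_1)^{-1}\psi\in\mathcal K_\ge . \tag{5.2}$$

*Proof.* By continuity we may assume that the $e_j$ are distinct.

*Step 1: continuation.* Let $I=\{0,1,\dots,2M\}$, and for arbitrary directions $n_i$ put

$$\kappa_i=z_i\ell_i\quad(1\le i\le2M),\qquad \kappa_0=(s,\vec 0)-\sum_{i\ge1}\kappa_i .$$

Let $s>0$, and let $z$ range over the convex set where $\operatorname{Im}z_i>0$ and $\sum_i\operatorname{Im}z_i<m/4$.

For a non-empty proper subset $S\subset I$, the vector $\pm\operatorname{Im}\kappa_S$ is a non-empty sum of terms $(\operatorname{Im}z_i)\ell_i$. So $\kappa_S\in\mathcal T$. Thus $\chi_I$ is analytic. It is the sum, over all orderings of $I$, of the product of the resolvents $R(\kappa_S)$ belonging to the $2M$ proper initial segments $S$, applied to $\psi$.

For small positive $z_i$ we have $\kappa_0\in V_+$. There Proposition 5.1 and Lemma 4.2 provide an analytic $u_I$. By Lemma 4.3(ii), for every $z$ in the convex set, $\chi_I$ is divisible along $s\mapsto(s,\vec0)$ at all $s>0$.

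*Step 2: choice of the hard momenta.* Let $\Lambda$ be large, and put $\theta_0=0$ and $\theta_j=\Lambda^j(-c,e_j)$. The vectors $\theta_1,\dots,\theta_M$ are resonant. Choose $n_{2j-1}\perp e_j$ and write

$$\theta_j-\theta_{j-1}=\tau_{2j-1}+\tau_{2j},\qquad \tau_i=a_i\ell_i .$$

This is possible because the condition that $\theta_j-\theta_{j-1}-a_{2j-1}\ell_{2j-1}$ be null is linear in $a_{2j-1}$. With $\beta=(1-c^2)/2c$, one finds as $\Lambda\to\infty$ that

$$\Lambda^{-j}\tau_{2j-1}\to\beta\,(1,n_{2j-1}),\qquad \Lambda^{-j}\tau_{2j}\to(-c-\beta,\ e_j-\beta n_{2j-1}).$$

The $d$-values of these limits are $(1+c)\beta$ and $-(1-c)(c+\beta)$. Their sum is $1-c\neq0$. So for large $\Lambda$,

$$\rho_j:=\frac1{d(\theta_{j-1}+\tau_{2j-1})}+\frac1{d(\theta_{j-1}+\tau_{2j})}\ne0 .$$

We claim that for large $\Lambda$ and non-empty $S\subset\{1,\dots,2M\}$,

$$d(-\tau_S)\ne0,\qquad\text{and}\qquad d(\tau_S)=0\ \text{ only if } S=\{1,\dots,2j\}\text{ for some }j. \tag{5.3}$$

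To see this, let $\{2j-1,2j\}$ be the last pair that meets $S$.

Suppose $S$ contains only one member of this pair. Then $\Lambda^{-j}\tau_S$ tends to a non-zero null vector, and both $d(\pm\tau_S)$ are non-zero.

Suppose $S$ contains both members. Then $\Lambda^{-j}d(-\tau_S)\to2c$. Also $\tau_S=\theta_j-\tau_{S'}$, where $S'=\{1,\dots,2j\}\setminus S$. If $S'\neq\emptyset$, let $i<j$ label the last pair that meets $S'$. Then $\Lambda^{-i}\tau_{S'}$ has a limit $\tau$, which is either a non-zero null vector or $(-c,e_i)$. Expanding $d$ at $\theta_j$ gives

$$\Lambda^{-i}d(\tau_S)\to-(\tau^0+c\,e_j\cdot\vec\tau).$$

This limit is non-zero for null $\tau$ because $c<1$. It is non-zero for $\tau=(-c,e_i)$ because $e_i\ne e_j$. This proves (5.3). Fix such a $\Lambda$.

*Step 3: the hard limit.* Put $z_i=La_i+z_i'$ and let $L\to\infty$. The leading part of $\kappa_S$ is $L\tau_S$ if $0\notin S$, and $-L\tau_{I\setminus S}$ if $0\in S$.

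By (5.3), an ordering has at most $M$ resonant initial segments. It has exactly $M$ if and only if it runs through the pairs in order and ends with $0$. By Lemma 3.2 all other orderings contribute $O(L^{-M-1})$. Hence, uniformly for $s$ in small discs,

$$L^M\chi_I\to\rho_1\cdots\rho_M\,(X(e_M)+\zeta_M)^{-1}\cdots(X(e_1)+\zeta_1)^{-1}\psi ,$$

where

$$\zeta_j=\sum_{i=1}^{2j}(1+c\,e_j\cdot n_i)\,z_i'-c\,e_j\cdot P-\lambda .$$

The limit is a vector $\xi$ independent of $s$, and it is divisible at every $s>0$. This means that $(H_P-\lambda+s)^{-1}\xi$ extends analytically across $(0,\infty)$. By Stone's formula, $\xi\in\mathcal K_\ge$.

The affine map $z'\mapsto\zeta$ is onto, so (5.2) holds for an open set of $\zeta$. Each $X(e_j)$ is bounded below and so has connected resolvent set. Analytic continuation gives (5.2) in general. ∎

**Proof of Theorem 2.3.** Let $\Pi$ be the projection onto the closed span of $\psi$ and the vectors (5.2). Its range lies in $\mathcal K_\ge$, and it commutes with the resolvents of every $X(e)$.

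Hence $\Pi$ preserves $D(H^f)$. On that domain it commutes with $P^f$ and with $X_0=H^f+\Phi(v)$, since these are linear combinations of the $X(e)$. It therefore also commutes there with

$$e^{iy\cdot P^f}X_0e^{-iy\cdot P^f}-X_0=\Phi\big((e^{iky}-1)v\big),\qquad y\in\mathbb R^3.$$

Let $\mathfrak m$ be the set of $f\in\mathfrak h_*$ such that $\Pi$ commutes with $W(tf)$ for all real $t$. It is a closed real subspace. It contains $(e^{iky}-1)v$, because $\mathcal K^\infty$ is a core for the corresponding field operator. It is invariant under $e^{it|k|}$, because $e^{itX_0}W(f)e^{-itX_0}$ equals $W(e^{it|k|}f)$ up to a phase.

Suppose a continuous real functional $\operatorname{Re}\int\bar hf$ vanishes on $\mathfrak m$. Then $\bar hv\in L^1$, and

$$\operatorname{Re}\int dk\,\bar h(k)v(k)\,e^{it|k|+iky}$$

does not depend on $y$. By the Riemann–Lebesgue lemma it vanishes. This function of $(t,y)$ is the Fourier transform of a sum of two measures, carried by the two sheets of the light cone. So $\bar hv=0$, and $h=0$. Thus $\mathfrak m=\mathfrak h_*$.

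It follows that $W(f)\psi\in\operatorname{Ran}\Pi\subset\mathcal K_\ge$ for every $f\in\mathfrak h_*$. Functions in $C_0(\mathbb R)$ of $H_P$ act termwise, so the assertion holds along the ultrafilter. The ultrafilter was arbitrary, so it holds for the ordinary limit. ∎

## 6 Uniqueness of the Mass Shell

For $N\ge1$, partition the shell $\{1/N\le|k|\le N\}$ into finitely many cells of diameter at most $1/2N^2$. Let $\mathfrak h_N$ be the span of their indicator functions, and let $Q_N$ be the projection onto $\mathfrak h_N^\perp$.

Let $\bar k$ be a fixed point of the cell containing $k$, and put $\bar k=k$ off the shell. Then $|k-\bar k|\le|k|/2N$, and $Q_N$ commutes with $\bar k$. It follows that

$$\tilde Q_N=|k|^{1/2}Q_N|k|^{-1/2}$$

has norm at most $2$ and tends strongly to $0$. The operator

$$A_N=d\Gamma(Q_N|k|Q_N)$$

measures the field energy outside the finitely many modes $\mathfrak h_N$.

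**Proposition 6.1.** *For each $P_0$ there are a constant $C$ and numbers $\epsilon_N\to0$ with the following property. If $\psi_\nu$ is a Weyl sequence at $(\lambda,P)$ and $a=\limsup_\nu\langle\psi_\nu,A_N\psi_\nu\rangle$, then*
$$\lambda\le E_{P_0}+|P-P_0|+\epsilon_N+C(a+\sqrt a).$$

*Proof.* The idea is to replace the state of the modes $\mathfrak h_N$ by an approximate ground state.

Finite-particle vectors built from $C_c(\mathbb R^3\setminus\{0\})$ are a form core for $H_{P_0}$. So there are unit vectors $\Psi_N\in\mathcal F(\mathfrak h_N)$ with $\langle\Psi_N,H_{P_0}\Psi_N\rangle\to E_{P_0}$. Their field energies are bounded.

Let $\bar H_{P_0}$ be obtained from $H_{P_0}$ by replacing $k$ with $\bar k$ in $H^f$ and $P^f$. Then $\pm(H_{P_0}-\bar H_{P_0})\le H^f/N$. On $\mathcal F=\mathcal F(\mathfrak h_N)\otimes\mathcal F(\mathfrak h_N^\perp)$, the Lipschitz bound on $\Theta$ gives

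$$\bar H_{P_0}\le\bar H^{(1)}\otimes1+1\otimes\big(2\,d\Gamma(Q_N|\bar k|)+\Phi(Q_Nv)\big).$$

Here $\bar H^{(1)}$ is the compression of $\bar H_{P_0}$ to $\mathcal F(\mathfrak h_N)$. The norms $\||\bar k|^{-1/2}Q_Nv\|$ are bounded in $N$. Therefore, for $\xi\in\mathcal F(\mathfrak h_N^\perp)$,

$$\langle\Psi_N\otimes\xi,H_P\,\Psi_N\otimes\xi\rangle\le(E_{P_0}+|P-P_0|+\epsilon_N)\|\xi\|^2+C\langle\xi,A_N\xi\rangle+C\|\xi\|\langle\xi,A_N\xi\rangle^{1/2}. \tag{6.1}$$

Expand $\psi_\nu=\sum_i\varphi_i\otimes\xi_{i,\nu}$, where $(\varphi_i)$ is an occupation number basis of $\mathcal F(\mathfrak h_N)$. Then

$$\sum_i\langle\xi_{i,\nu},A_N\xi_{i,\nu}\rangle=\langle\psi_\nu,A_N\psi_\nu\rangle .$$

The mean number of bosons in $\mathfrak h_N$ is at most $N\langle\psi_\nu,H^f\psi_\nu\rangle$, which is bounded in $\nu$. So there is a finite set $J$ with $\sum_{i\in J}\|\xi_{i,\nu}\|^2\ge\frac12$ for all $\nu$.

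The rank-one operator $|\Psi_N\rangle\langle\varphi_i|$ on $\mathcal F(\mathfrak h_N)$ is a norm limit of integrals $\int F(f)W(f)\,df$ with $F\in L^1(\mathfrak h_N)$. It maps $\psi_\nu$ to $\Psi_N\otimes\xi_{i,\nu}$. By Theorem 2.3 and dominated convergence, the spectral weight of this vector below $\lambda-\eta$ tends to zero for each $\eta>0$. Hence

$$\liminf_\nu\ \langle\Psi_N\otimes\xi_{i,\nu},(H_P-\lambda)\,\Psi_N\otimes\xi_{i,\nu}\rangle\ge0 .$$

Sum over $i\in J$ and use (6.1). ∎

**Proof of Theorem 2.2.** We may normalize the $\phi_\nu$. Then $\psi_\nu=W(\alpha_\nu)\phi_\nu$ is a Weyl sequence, so $\lambda\ge E_P$. Since $W(\alpha)^*b(k)W(\alpha)=b(k)+i\alpha(k)$,

$$\langle\psi_\nu,A_N\psi_\nu\rangle=\|\tilde Q_Nh_\nu\|^2,\qquad h_\nu(k)=|k|^{1/2}\big(b(k)+i\alpha_\nu(k)\big)\phi_\nu .$$

By assumption $h_\nu$ converges in $L^2(\mathbb R^3;\mathcal F)$. So the number $a$ of Proposition 6.1 tends to $0$ as $N\to\infty$. Taking $P_0=P$ gives $\lambda\le E_P$. ∎

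## 7 Relaxation to the Mass Shell

We identify $\mathcal H$ with $L^2(dP;\mathcal F)$, so that $b(k)$ and $A_N$ act on the fibers. Write $\psi_t=e^{-itH}\psi$. The next lemma says that field energy which is not radiated stays in finitely many modes attached to the particle.

**Lemma 7.1.** *For $\psi\in D(H)$,*
$$\limsup_{N\to\infty}\ \limsup_{t\to\infty}\ \langle\psi_t,A_N\psi_t\rangle\le4\,\langle\psi,H^{\rm rad}\psi\rangle .$$

*Proof.* In $\mathfrak L=L^2(\mathbb R\times S^2,dr\,dn;\mathcal H)$ consider

$$y_t(r,n)=r^{3/2}b(rn)\psi_t,\qquad w(r,n)=r^{3/2}v(rn)\qquad(r>0),$$

both extended by zero to $r\le0$. Let $\mathbb D$ act by $H_{P-rn}+r$ for all real $r$. We transfer $\tilde Q_N$ to polar coordinates and extend it by zero. Then $\langle\psi_t,A_N\psi_t\rangle=\|\tilde Q_Ny_t\|^2$.

The pull-through formula gives $i\partial_ty_t=\mathbb Dy_t+w\psi_t$ in integrated form. By (B.1), $e^{it\mathbb D}y_t$ converges weakly to a vector $y^+$ with $\|y^+\|^2=\langle\psi,H^{\rm rad}\psi\rangle$. Put $z_t=y_t-e^{-it\mathbb D}y^+$. Since $\|\tilde Q_N\|\le2$, it suffices to prove

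$$\limsup_{N\to\infty}\ \limsup_{t\to\infty}\ \|\tilde Q_Nz_t\|=0 . \tag{7.1}$$

Duhamel's formula gives two representations, the first as a weak improper integral:

$$z_t=i\int_0^\infty e^{is\mathbb D}w\psi_{t+s}\,ds=e^{-it\mathbb D}(y_0-y^+)-i\int_0^te^{-is\mathbb D}w\psi_{t-s}\,ds. \tag{7.2}$$

Let $Y=i\partial_r$ and $\mu=m/4$. Conjugation by $e^{-\mu Y}$ replaces $r$ by $r-i\mu$. By (A.1), the imaginary part of $\mathbb D$ then becomes at most $-(1-c)\mu$. Hence, for $s\ge0$,

$$\|\mathbb 1(Y\le a)\,e^{-is\mathbb D}\,\mathbb 1(Y\ge a')\|\le e^{\mu(a-a'-(1-c)s)} . \tag{7.3}$$

The function $w$ is a constant times $\max(r,0)\varrho(rn)$. Its Fourier transform in $r$ is $O(|Y|^{-2})$, so $\|\mathbb 1(|Y|\ge a)w\|\le C(1+a)^{-3/2}$.

Let $a$ be real with $\beta=(1-c)s-a\ge0$. Split $w$ at $|Y|=\beta/2$, and use (7.3) and its adjoint. Regarding $w$ as a map $\mathcal H\to\mathfrak L$, we obtain

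$$\|\mathbb 1(Y\le a)e^{-is\mathbb D}w\|+\|\mathbb 1(Y\ge-a)e^{is\mathbb D}w\|\le C(1+\beta)^{-3/2}. \tag{7.4}$$

Let $K\ge1$. The first formula in (7.2) and (7.4) give

$$\|\mathbb 1(Y\ge K)z_t\|\le CK^{-1/2}\|\psi\| .$$

By (7.3), $\mathbb 1(Y\le-K)e^{-it\mathbb D}\to0$ strongly. So the second formula in (7.2) gives

$$\limsup_{t\to\infty}\|\mathbb 1(Y\le-K)z_t\|\le CK^{-1/2}\|\psi\| .$$

For the remaining region,

$$\|\tilde Q_N\mathbb 1(|Y|<K)z_t\|\le\|\psi\|\int_0^\infty\|\tilde Q_N\mathbb 1(|Y|<K)e^{is\mathbb D}w\|\,ds .$$

By (7.4), the integrand has an integrable bound independent of $N$. For fixed $s$, the operator function $e^{is\mathbb D}w$ of $(r,n)$ is norm-continuous and square integrable. It is therefore an $L^2$-limit of finite sums of scalar functions times fixed operators. Since $\tilde Q_N\to0$ strongly, the integrand tends to zero as $N\to\infty$.

Dominated convergence, followed by $K\to\infty$, proves (7.1). ∎

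**Proof of Theorem 2.1(i).** Let $(\lambda_0,P_0)$ lie in the joint spectrum of $(H^{\rm el},P^{\rm el})$, and let $0<\delta<1$. By Proposition 1.1(iii) there is a unit vector $\psi$ in the spectral subspace where

$$|H^{\rm el}-\lambda_0|\le\delta,\qquad |P^{\rm el}-P_0|\le\delta,\qquad H^{\rm rad}\le\delta .$$

On this subspace $|H-\lambda_0|\le2\delta$ and $|P-P_0|\le2\delta$. Thus $\lambda_0\ge E_{P_0}-4\delta$.

For the opposite inequality, take $N$ large. By Lemma 7.1, $\langle\psi_t,A_N\psi_t\rangle\le5\delta$ for all large $t$. Choose $0\ne\varphi\in C_c^\infty(1,2)$ and put

$$\psi^T_\lambda=\int\varphi(t/T)\,e^{it\lambda}\psi_t\,dt .$$

For large $T$, Plancherel's theorem in $\lambda$ gives

$$\int\|A_N^{1/2}\psi_\lambda^T\|^2d\lambda\le5\delta\int\|\psi^T_\lambda\|^2d\lambda,\qquad \int\|(H-\lambda)\psi_\lambda^T\|^2d\lambda\le \frac C{T^2}\int\|\psi^T_\lambda\|^2d\lambda .$$

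These are integrals over $\lambda$ and the fiber variable $P$. So for some $(\lambda_T,P_T)$ the fiber component of $\psi^T_{\lambda_T}$ is non-zero and satisfies both inequalities with doubled constants. Necessarily $|P_T-P_0|\le2\delta$ and $|\lambda_T-\lambda_0|\le2\delta+O(1/T)$.

Normalize these components and pass to a subsequence $T\to\infty$. The result is a Weyl sequence at some $(\lambda,P)$ with $|\lambda-\lambda_0|\le2\delta$ and $|P-P_0|\le2\delta$, for which $a\le10\delta$. Proposition 6.1 yields

$$\lambda_0\le E_{P_0}+\epsilon_N+C\sqrt\delta .$$

Let $N\to\infty$ and then $\delta\to0$. The joint spectrum therefore lies on the graph of $E$.

The two inequalities in (i) follow from $|E_P-E_{P^{\rm el}}|\le c|P^{\rm rad}|\le cH^{\rm rad}$. ∎

**Proof of Theorem 2.1(ii).** The projection onto the orthogonal complement of the span commutes with all $W^+(f)$. If it were non-zero, Proposition 1.1(iii) would give a non-zero vector in its range with $H^{\rm rad}\le\delta/2$. By part (i), that vector lies in $\operatorname{Ran}\mathbb 1(H\le E_P+\delta)$, and hence in the span. This is a contradiction. ∎

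**Proof of Theorem 2.1(iii).** Put $V=\nabla\Theta(p)$ and

$$\bar V_t=\frac1t\int_0^te^{isH}Ve^{-isH}\,ds .$$

Then $x(t):=e^{itH}xe^{-itH}=x+t\bar V_t$ on $D(x)$. Fix $P_0\in\mathcal R$ and set

$$u=\nabla E_{P_0},\qquad \Pi_\delta=\mathbb 1\big(H\le E_P+\delta,\ |P-P_0|\le\delta\big).$$

From $E_{P+q}\le H_{P+q}\le H_P+q\cdot V+Cq^2$ we get

$$\Pi_\delta\,q\cdot V\,\Pi_\delta\ge\big(E_{P_0+q}-E_{P_0}-3\delta-Cq^2\big)\Pi_\delta .$$

Taking $|q|=\sqrt\delta$ in all directions shows that $\epsilon(\delta):=\|\Pi_\delta(V-u)\Pi_\delta\|\to0$ as $\delta\to0$.

The operator $\bar V_t$ commutes with $P$, and $\|[H,\bar V_t]\|=O(1/t)$. In each fiber a spectral gap separates $\Pi_\delta$ from $1-\Pi_{2\delta}$. Hence $(1-\Pi_{2\delta})\bar V_t\Pi_\delta\to0$.

Fix $q$ and let $Z_t=e^{iq\cdot x(t)/t}$. Approximating by vectors in $D(x)$, we obtain for $\psi\in\operatorname{Ran}\Pi_\delta$

$$\limsup_{t\to\infty}\|(Z_t-e^{iq\cdot u})\psi\|\le|q|\,\epsilon(2\delta)\,\|\psi\| . \tag{7.5}$$

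Let $Z$ be a weak cluster point of $Z_t$. Conjugation by $Z_t$ changes $H$ and $P$ by $O(1/t)$ in norm, so $Z$ commutes with both. Also $Z_t$ commutes with the time-$t$ approximant of $W^+(f)$, so $Z$ commutes with $W^+(f)$. Hence $Z$ commutes with $P^{\rm el}$.

Consider the spectral projection on which

$$|Z-e^{iq\cdot u}|>|q|\,\epsilon(4\delta)\qquad\text{and}\qquad |P^{\rm el}-P_0|\le\delta .$$

It commutes with all $W^+(f)$. If it were non-zero, its range would contain a non-zero vector with $H^{\rm rad}\le\delta$. By part (i) this vector lies in $\operatorname{Ran}\Pi_{2\delta}$, which contradicts (7.5). Therefore

$$\big\|(Z-e^{iq\cdot u})\,\mathbb 1(|P^{\rm el}-P_0|\le\delta)\big\|\le|q|\,\epsilon(4\delta).$$

Cover $\mathcal R$ by countably many such balls and use the continuity of $\nabla E$ on $\mathcal R$. This gives $Z=e^{iq\cdot\nabla E_{P^{\rm el}}}$ on $\operatorname{Ran}\mathbb 1(P^{\rm el}\in\mathcal R)$.

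The limit is unique and isometric on this subspace, so $Z_t$ converges strongly there, for every $q$. This is strong resolvent convergence of $x(t)/t$, and it implies the claim for bounded continuous $F$. ∎

## Appendix A. Proofs of Lemmas 3.1 and 3.2

*Proof of Lemma 3.1.* (i) Let $a,b\in\mathbb R^3$ with $|b|<m/2$, and put $\omega=\sqrt{(a+ib)^2+m^2}$. Then $\operatorname{Re}\omega^2\ge a^2+\frac34m^2$. So $\Theta$ is analytic with bounded gradient in this strip. Moreover,

$$2(\operatorname{Im}\omega)^2=|\omega^2|-\operatorname{Re}\omega^2\le(a^2+b^2+m^2)-(a^2-b^2+m^2),$$

which gives

$$|\operatorname{Im}\Theta(a+ib)|\le c|b| . \tag{A.1}$$

On $\mathcal T$, the imaginary part of $D(\kappa)$ is thus a bounded operator of definite sign and of modulus at least $\gamma(\kappa)$. This proves (i).

(ii) The commutator $[(1+H^f)^j,\Phi(v)]$ is a finite sum of field operators with form factors proportional to $|k|^iv$, multiplied by $(1+H^f)^{j-i}$, with $i\ge1$. By (3.1),

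$$\|[(1+H^f)^j,\Phi(v)]\xi\|\le C\|\xi\|_{j-1/2}. \tag{A.2}$$

Hence $B=D(\kappa)-H^f$ satisfies $\|B\xi\|_j\le c\|H^f\xi\|_j+C\|\xi\|_{j+1/2}$. For large $\mu$, the operator $B(H^f+\mu)^{-1}$ is a strict contraction in the norms $\|\cdot\|_i$, $i\le j$. So $(D(\kappa)+\mu)^{-1}$ gains one power of $H^f$. Now iterate

$$w=(D(\kappa)+\mu)^{-1}\big(D(\kappa)w+\mu w\big).$$

The same argument applies to $X(e)$ and to $H^f+\Phi(v)$.

(iii) Only $\Phi(v)$ fails to commute with $H^f$. So (i) and (A.2) give

$$\gamma(\kappa)\,\|R\xi\|_j\le\|\xi\|_j+C\|R\xi\|_{j-1/2}.$$

Interpolate the last norm between $\|R\xi\|_j$ and $\|R\xi\|$, and absorb the former. ∎

*Proof of Lemma 3.2.* Write $R=R(L\tau+\kappa)$ and $B=D(L\tau+\kappa)-L\,d(\tau)$. The gradient of $\Theta$ is bounded, so $\|B\xi\|_j\le C\|\xi\|_{j+1}$ uniformly in $L$.

If $d=d(\tau)\ne0$, then $R=(Ld)^{-1}(1-RB)$. Inserting this identity into itself gives

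$$LR-\frac1d=-\frac1{Ld^2}(1-RB)B .$$

Part (i) follows from Lemma 3.1(iii).

For (ii), Taylor's theorem gives, for all real $p$,

$$\big|\Theta(p-L\vec\tau-\vec\kappa)-cL|\vec\tau|+c\,e\cdot(p-\vec\kappa)\big|\le C(1+p^2)/L .$$

Put $p=P-P^f$ and apply the second resolvent identity. Note that $|\operatorname{Im}\zeta|\ge\gamma(\kappa)$. ∎

## Appendix B. Proof of Proposition 1.1

(i) By (A.1), $\|e^{b\cdot x}e^{-itH}e^{-b\cdot x}\|\le e^{c|b||t|}$ for $|b|<m/2$. If $\psi$ has bounded support in $x$, then $\|\mathbb 1(|x|>\frac{1+c}2t)\psi_t\|$ decays exponentially.

Let $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$. The time derivative of the approximant of $W^+(f)$, applied to $\psi$, has norm $\|G(t,x)\psi_t\|$, where

$$G(t,x)=-2\operatorname{Im}\int dk\,v(k)f(k)\,e^{ikx-it|k|}.$$

The function $G$ is bounded. By non-stationary phase it is $O(t^{-2})$ for $|x|\le\frac{1+c}2t$. So the limit exists by Cook's method. The bound (3.1), together with conservation of energy, extends it to $f\in\mathfrak h_*$ and gives strong continuity in $f$. The Weyl relations pass to the limit.

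(ii) For $\psi\in D(H)$, the vectors $e^{it(H+|k|)}|k|^{1/2}a(k)\psi_t$ are bounded in $L^2(dk;\mathcal H)$. By (i),

$$e^{it(H+|k|)}|k|^{1/2}a(k)\psi_t\ \rightharpoonup\ |k|^{1/2}a^+(k)\psi\quad\text{weakly in }L^2(dk;\mathcal H). \tag{B.1}$$

The number form of $W^+$ over $L^2(|k|>\epsilon)$ is therefore densely defined. A regular Weyl system with this property is a multiple of the Fock representation [BR, Theorem 5.2.14]. Thus

$$\mathcal H\cong\mathcal F\big(L^2(|k|>\epsilon)\big)\otimes\mathcal H_\epsilon ,$$

where $\mathcal H_\epsilon$ is the space of vacua.

Space-time translations act on $W^+(f)$ by the free translations of $f$. They therefore preserve $\mathcal H_\epsilon$, and

$$(H,P)=(H^{\rm rad}_\epsilon,P^{\rm rad}_\epsilon)+1\otimes(H,P)|_{\mathcal H_\epsilon}.$$

Here the first pair is the free energy–momentum of the first factor. All these operators commute. As $\epsilon\downarrow0$, the operators $H^{\rm rad}_\epsilon$ increase, and they are bounded by $H-\inf\operatorname{Spec}H$. The increments of $P^{\rm rad}_\epsilon$ are dominated by those of $H^{\rm rad}_\epsilon$. The limits have the stated properties.

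(iii) Since $H^{\rm rad}-H^{\rm rad}_\epsilon\downarrow0$, the projection $T\,\mathbb 1(H^{\rm rad}-H^{\rm rad}_\epsilon\le\delta)$ is non-zero for small $\epsilon$. It commutes with the Weyl operators of the first factor, so it has the form $1\otimes T'$. On $\Omega\otimes\operatorname{Ran}T'$, with $\Omega$ the vacuum, we have $H^{\rm rad}_\epsilon=0$. Hence $H^{\rm rad}\le\delta$ there. ∎
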